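\documentclass{amsart}
\usepackage{amsmath, amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem*{theorem*}{Theorem}
\newtheorem*{corA}{Corollary A}
\newtheorem*{corB}{Corollary B}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}[theorem]{Definition}

\def\alg{\operatorname{alg}}
\def\fix{\operatorname{Fix}}
\def\sadim{\operatorname{sadim}}
\def\trdeg{\operatorname{trdeg}}
\def\ord{\operatorname{ord}}
\def\aut{\operatorname{Aut}}
\def\gal{\operatorname{Gal}}
\def\reg{\operatorname{reg}}
\def\AA{\mathbb{A}}
\def\CC{\mathbb{C}}
\def\PP{\mathbb{P}}
\def\QQ{\mathbb{Q}}
\def\ZZ{\mathbb{Z}}
\def\FF{\mathcal{F}}
\def\OO{\mathcal{O}}
\def\dto{\dashrightarrow}

\begin{document}

\title{On dense orbits of ramified endomorphisms}
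\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\phi$ be a quasi-finite endomorphism of a normal quasi-projective variety over an algebraically closed field of characteristic zero. Suppose that no iterate of $\phi$ preserves a nontrivial fibration, and that the iterates ramify along infinitely many divisors. It is shown that $\phi$ has a Zariski dense orbit. There is no restriction on the dimension or the dynamical degrees, and $\phi$ need not extend to a compactification. In particular, the Zariski dense orbit conjecture holds for every finite noninvertible polynomial self-map of $\AA^n$ none of whose iterates preserves a nontrivial fibration.
\end{abstract}

\maketitle

\section{Introduction}
\noindent
Let $k$ be an algebraically closed field of characteristic zero. Varieties are irreducible and quasi-projective, and a {\em rational dynamical system} $(X,\phi)$ is a variety together with a dominant rational self-map. A nonconstant rational function fixed by $\phi^*$ prevents any orbit from being Zariski dense. The {\em Zariski dense orbit conjecture} of Zhang~\cite{zhang}, Amerik--Campana~\cite{ac} and Medvedev--Scanlon~\cite{ms} predicts that when there is no such function, some point of $X(k)$ has a dense orbit. This is known for uncountable $k$, see~\cite{ac,bgr}. Over a countable field such as $\QQ^{\alg}$, the difficulty is that countably many proper invariant subvarieties, of unbounded degree, might contain every $k$-point.

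The basic case is that of systems which cannot be broken into smaller ones. A {\em factor} of $(X,\phi)$ is a system $(Y,\psi)$ with a dominant equivariant rational map $X\dto Y$. Up to birational equivalence, factors correspond to the fields between $k$ and $k(X)$ that $\phi^*$ maps into themselves.

\begin{definition}
A system $(X,\phi)$ is {\em primitive} if each of its factors has dimension $0$ or $\dim X$. It is {\em totally primitive} if $(X,\phi^N)$ is primitive for every $N\geq1$.
\end{definition}

We will be concerned with morphisms $\phi:X\to X$ that are quasi-finite, that is, have finite fibres. There is no loss in taking $X$ to be normal.

\begin{definition}
A quasi-finite endomorphism $\phi$ of a normal variety $X$ is {\em essentially ramified} if there are infinitely many prime divisors of $X$ along which some iterate of $\phi$ is ramified.
\end{definition}

If there are only finitely many such divisors, then $\phi$ maps their complement into itself. So the definition excludes exactly those maps that are \'etale in codimension one on a nonempty invariant open set.

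We prove the following, as Theorem~\ref{main} below.

\begin{theorem*}
Suppose $\phi$ is a quasi-finite endomorphism of a normal variety $X$ over $k$. If $\phi$ is totally primitive and essentially ramified, then some point of $X(k)$ has a Zariski dense orbit.
\end{theorem*}

For polynomial maps the hypothesis on ramification simplifies. The following is Corollary~\ref{poly}.

\begin{corA}
Suppose $\phi:\AA^n\to\AA^n$ is a totally primitive polynomial map over $k$, with finite fibres and nonconstant Jacobian determinant. Then some point of $k^n$ has a Zariski dense orbit.

If, moreover, $\phi$ is essentially ramified and has algebraic coefficients, then for some number field $K$ a positive proportion of the points of $\OO_K^n$ have dense orbits.
\end{corA}

The conditions on the fibres and the Jacobian hold for every finite polynomial map that is not an automorphism. They hold, for instance, for the map
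$$(x_1,\dots,x_n)\mapsto\big(x_2,\dots,x_n,\ x_1^2+P(x_2,\dots,x_n)\big),$$
where $P$ is an arbitrary polynomial. For $n\geq2$ this map has topological degree $2$ and does not extend to $\PP^n$.

The Theorem also passes to products. This is Corollary~\ref{products}.

\begin{corB}
If $(X_1,\phi_1),\dots,(X_s,\phi_s)$ each satisfy the hypotheses of the Theorem, then their product has a $k$-point with Zariski dense orbit. In particular, so does every cartesian power of such a system.
\end{corB}

\begin{remark}
We do not prove the whole conjecture. The argument says nothing about birational maps. It does not apply to rational maps having no quasi-finite model, nor to imprimitive maps in general.
\end{remark}

Earlier results restrict the dimension, the shape of the map, or its dynamical degrees. The conjecture is known for coordinatewise polynomial maps~\cite{ms}, for polynomial maps of $\AA^2$~\cite{xie17}, for endomorphisms of smooth projective surfaces and of $(\PP^1)^n$~\cite{xie19}, for regular self-maps of semiabelian varieties~\cite{gs}, and for birational maps over $\QQ^{\alg}$ whose first dynamical degree exceeds the third~\cite{mx}. Finite endomorphisms of quasi-projective varieties are studied in~\cite{jsxz}, where the conjecture is proved for several classes of smooth affine surfaces.

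The work closest to ours in method is that of Xu~\cite{xu} on hyper-K\"ahler fourfolds. He combines Hilbert irreducibility with the $p$-adic method of Amerik~\cite{amerik} to produce orbit closures on which the map has its full topological degree. We borrow this idea in Lemmas~\ref{exist} and~\ref{isfull}. In his setting the proper orbit closures are divisors. Here they may have any codimension, and the main task is to rule them out.

The new step is a uniform one. We show that invariant subvarieties of full degree, outside a fixed proper closed set, are covered by curves whose degree is bounded {\em independently of the subvariety}. The $S$-unit theorem over function fields forces the iterates of a curve to meet the ramification locus often. Inside a subvariety of full degree, each such meeting makes the canonical class more negative, and bend-and-break produces the curves. These curves generate invariant fibrations with fibres of bounded degree, which then fit together into a single invariant family on $X$. By the theorem of Bell, Moosa and Satriano~\cite{bms}, such a family forces a primitive map to be birational.

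Section~\ref{sect:fam} treats invariant families, for arbitrary rational dynamical systems. Section~\ref{sect:ram} contains the uniform bound (Proposition~\ref{curves}). In Section~\ref{sect:proof} we choose the points and prove the Theorem and its Corollaries.

\medskip
{\bf Conventions.}
Any given system is defined over a finitely generated field $K$, and our hypotheses descend to $K^{\alg}$. So from now on $k=K^{\alg}$, viewed as a subfield of $\CC$. Unless we say otherwise, points are complex points, and {\em generic} means generic over $k$. {\em Independent} means algebraically independent. The {\em locus} of a point over a field is the smallest closed set defined over that field which contains it. We write $k(F)$ for the field of definition over $k$ of a closed set $F$.

\bigskip
\section{Invariant families}
\label{sect:fam}

\subsection{Chains}
The two lemmas of this subsection are versions of well known facts. The first goes back to Campana; see~\cite[Section~IV.4]{kollar}. The second is the multiplicity argument familiar from the work of Campana, Nadel and Koll\'ar--Miyaoka--Mori on Fano varieties; compare~\cite[Section~V.2]{kollar}. We prove them in the form that we need.

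Let $Z$ be a variety over $k$. An irreducible closed subset of $Z_\CC$ is {\em covering} if it contains a generic point of $Z$. Fix a set $\FF$ of covering subvarieties that is stable under $\aut(\CC/k)$. A {\em chain} is a sequence $(z_0,F_1,z_1,\dots,F_s,z_s)$ in which $z_0$ is generic in $Z$, and for each $j\geq1$:
\begin{itemize}
\item $F_j\in\FF$, and $z_{j-1}$ is generic in $F_j$ over $k(F_j)$;
\item $k(F_j)$ is independent from the earlier terms over $k(z_{j-1})$;
\item $z_j$ is generic in $F_j$ over all the earlier terms.
\end{itemize}
Let $L_\FF\subseteq k(Z)$ be the field of rational functions that are constant on each member of $\FF$. It is relatively algebraically closed in $k(Z)$. For generic $z\in Z$, the {\em leaf} $\Lambda(z)$ is the locus of $z$ over the field $L_\FF(z):=\{h(z):h\in L_\FF\}$. Leaves are geometrically irreducible, and a chain starting at $z_0$ stays in $\Lambda(z_0)$.

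\begin{lemma}
\label{chain}
For generic $z_0\in Z$ there is a chain of length $s\leq\dim\Lambda(z_0)$ whose endpoint $z_s$ is generic in $\Lambda(z_0)$ over $k(z_0)$.
\end{lemma}

\begin{proof}
Given a chain, let $T\subseteq\Lambda(z_0)$ be the locus of $z_s$ over $k(z_0)^{\alg}$. If we extend the chain by one step, the new locus contains $F_{s+1}$, hence $z_s$, hence $T$. So there is a chain with $s\leq\dim T$ such that no one-step extension enlarges $T$.

Let $w$ be generic in $T$ over $k(z_0)^{\alg}$. Suppose $(w,F,w')$ is a chain that is independent from $z_0$ over $k(w)$. Some conjugate of it over $k(z_0)^{\alg}$ extends the chosen chain. Hence $w'$ is again generic in $T$ over $k(z_0)^{\alg}$. By induction, the same holds for the endpoint of any chain from $w$ that is independent from $z_0$ over $k(w)$.

Take any $\tau\in\aut(\CC/k)$ with $\tau(z_0)=w$. Then $\tau(T)$ is the locus over $k(w)^{\alg}$ of the endpoint of a chain from $w$. Moving this chain over $k(w)^{\alg}$, we may make it independent from $z_0$. Therefore $\tau(T)\subseteq T$, and the two are equal by dimension. As $\tau$ was arbitrary, $T$ is defined over $k(z_0)$. Write $k(T)=k(h(z_0))$ for a tuple $h$ from $k(Z)$. Since $\tau(T)=T$, we have $h(w)=h(z_0)$ and $z_0=\tau^{-1}(w)\in T$.

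This holds for every choice of $w$, so $h(w)=h(w')$ for each chain $(w,F,w')$ as above. Thus $h$ is constant on $F$. Every member of $\FF$ is conjugate to such an $F$, so $h$ is a tuple from $L_\FF$. Hence $T$ contains $z_0$ and is defined over $L_\FF(z_0)$, which gives $T=\Lambda(z_0)$.
\end{proof}

\begin{lemma}
\label{leafdeg}
Suppose $Z\subseteq\PP^M$ is projective and $\FF$ consists of curves of degree at most $b$. If the leaves have dimension $e\geq1$, then they have degree at most $(eb)^e$.
\end{lemma}

\begin{proof}
Take a chain as in Lemma~\ref{chain}. Put $\Lambda=\Lambda(z_0)$ and $k_0=L_\FF(z_0)^{\alg}$. Each $z_j$ is generic in $\Lambda$ over $k_0$, and so is a smooth point of $\Lambda$. Let $P$ be a form of degree $t$ that does not vanish identically on $\Lambda$. We claim that its orders of vanishing on $\Lambda$ satisfy
$$\ord_{z_{j-1}}P\leq\ord_{z_j}P+tb.$$

Note that $k_0\subseteq k(F_j)^{\alg}$. Spread out the normalisation of $F_j$ to a smooth projective family of curves $\mathcal C\to S$ over a smooth $k_0$-variety $S$, with a dominant morphism $\epsilon:\mathcal C\to\Lambda$. The normalisation of $F_j$ is the fibre $\mathcal C_a$ over a point $a$ generic over $k_0$. Both $z_{j-1}$ and $z_j$ lift to points of $\mathcal C_a$ that are generic in $\mathcal C$ over $k_0$. At these points $\epsilon$ is smooth, and so preserves orders of vanishing. Let $\mu$ be the order of $\epsilon^*P$ along $\mathcal C_a$. The leading term of $\epsilon^*P$ is a nonzero element of
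$$H^0\big(\mathcal C_a,\epsilon^*\OO(t)\big)\otimes\mathfrak m_a^\mu/\mathfrak m_a^{\mu+1}.$$
The line bundle here has degree at most $tb$. So at every point of $\mathcal C_a$ the order of $\epsilon^*P$ lies between $\mu$ and $\mu+tb$. This proves the claim.

If $P$ has coefficients in $k(z_0)$ then $P(z_s)\neq0$, and so $\ord_{z_0}P\leq etb$. The space of forms of degree $t$ on $\Lambda$ therefore has dimension at most $\binom{etb+e}{e}$. Now let $t$ tend to infinity.
\end{proof}

\medskip
\subsection{Families in a primitive system}

\begin{definition}
An {\em invariant family} on $(X,\phi)$ consists of a rational dynamical system $(Y,\psi)$ and a family of subvarieties $F_y\subseteq X$ parameterised by $Y$, all over $k$, such that for generic $y$:
\begin{itemize}
\item $F_y$ is covering, and $k(F_y)=k(y)$;
\item $F_{\psi(y)}$ is the closure of $\phi(F_y)$.
\end{itemize}
The family is {\em regular} if $k(x)$ is relatively algebraically closed in $k(x,y)$ when $x$ is generic in $F_y$ over $k(y)$.
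\end{definition}

Recall from~\cite{bms} that the {\em stabilised algebraic dimension} $\sadim(X,\phi)$ is the largest transcendence degree of the fixed field of $k(X\times Y')$ over the fixed field of $k(Y')$, as $(Y',\psi')$ varies. Theorem~4.6 of~\cite{bms} says that this is also the largest dimension of a factor of $(X,\phi)$ on which the map belongs to an algebraic group action.

The next proposition is a geometric form of the dichotomy between one-based and fixed-field-internal systems in the model theory of difference fields; see~\cite{ch}. The use of jets is due to Pillay and Ziegler~\cite{pz}, following Campana and Fujiki.

\begin{proposition}
\label{nofamily}
Suppose $(X,\phi)$ is primitive and has a regular invariant family with $0<\dim F_y<\dim X$. Then $\phi$ is birational.
\end{proposition}

\begin{proof}
Let $y$ be generic in $Y$, and let $x$ be generic in $F_y$ over $k(y)$. The pair $(\phi(x),\psi(y))$ is of the same kind, so $(x,y)\mapsto(\phi(x),\psi(y))$ defines an endomorphism $\sigma$ of $k(x,y)$. Let $G_x\subseteq Y$ be the locus of $y$ over $k(x)$. By regularity it is geometrically irreducible. As $x$ and $\phi(x)$ are interalgebraic, $G_{\phi(x)}$ is the closure of $\psi(G_x)$. Hence $k(G_x)$ is a $\sigma$-stable subfield of $k(x)$. It is not $k$, since $F_y\neq X$. By primitivity, $x$ is algebraic over $k(G_x)$.

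Call an extension of difference fields $P\subseteq P'$ {\em linear} if there are a subspace $S\subseteq(P')^q$ and a matrix $A\in\operatorname{GL}_q(P)$ such that $\sigma(S)$ spans $AS$, and $P'$ is generated over $P$ by the ratios of the Pl\"ucker coordinates of $S$.

We claim that $k(x)\subseteq k(x,y)$ is linear. Consider the $k(x)$-vector space $J_t=\OO_{X,x}/\mathfrak m_x^t$, where $x$ is viewed as a rational point of $X_{k(x)}$. Let $S_t\subseteq J_t\otimes k(x,y)$ be the image of the ideal of $F_y$. The $S_t$ together determine $F_y$, so for large $t$ the Pl\"ucker ratios of $S_t$ generate $k(x,y)$ over $k(x)$. Applying $\sigma$ to $J_t$ and $S_t$ gives the corresponding objects for $\phi(x)$ and $F_{\psi(y)}$. Now $\phi$ is \'etale at $x$, and $\phi^{-1}(F_{\psi(y)})$ agrees with $F_y$ near $x$. So pullback by $\phi$ is an isomorphism, defined over $k(x)$, that takes the new objects back to $J_t$ and $S_t$. This proves the claim. The same argument, applied to $G_x$ at $y$, shows that $k(y)\subseteq k(y)k(G_x)$ is linear.

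Let $\FF$ be the set of all $F_y$ with $y$ generic. The field $L_\FF$ is $\phi^*$-stable, and has transcendence degree less than $\dim X$ because $\dim F_y>0$. Hence $L_\FF=k$. By Lemma~\ref{chain} there is a chain $(x_0,F_{y_1},x_1,\dots,F_{y_s},x_s)$ with $x_s$ independent from $x_0$ over $k$. Over the earlier terms, $y_j$ is generic in $G_{x_{j-1}}$ and $x_j$ is generic in $F_{y_j}$. These varieties are geometrically irreducible, so any two chains of length $s$ are conjugate over $k$. Applying $\phi$ and $\psi$ to the terms of a chain gives another chain. We therefore obtain an endomorphism $\sigma$ of
$$\Omega=k(x_0,y_1,x_1,\dots,y_s,x_s).$$
By the previous two paragraphs, $\Omega$ is reached from $k(x_0)$ by a tower of difference field extensions, each of which is linear or algebraic.

Let $P\subseteq P'$ be the first step in this tower such that $x_s$ is not independent from $P'$ over $k$. It cannot be algebraic, so it is linear, say with data $S$ and $A$. Adjoin to $\Omega$ a $q\times q$ matrix $T$ of indeterminates, and set $\sigma(T)=AT$. The tuple $c$ of Pl\"ucker ratios of $T^{-1}S$ is fixed by $\sigma$, and $P'(T)=P(T)(c)$. Put $P_1=P(T)$ and $Q=P_1(x_s)$. Then $x_s$ is generic in $X$ over $P_1$ but not over $P_1(c)$. It follows that $\trdeg(c/Q)<\trdeg(c/P_1)$.

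The fixed field of $\Omega(T)$ is linearly disjoint from $Q$ over $\fix Q$; see the proof of~\cite[Lemma~4.1]{bms}. Thus
$$\trdeg(c/\fix Q)=\trdeg(c/Q)<\trdeg(c/P_1)\leq\trdeg(c/\fix P_1),$$
and so $\fix Q$ is transcendental over $\fix P_1$. But $P_1$ is the function field of a rational dynamical system $(Y',\psi')$, and $Q$ is that of $(X\times Y',\phi\times\psi')$. Therefore $\sadim(X,\phi)>0$.

By~\cite[Theorem~4.6]{bms}, $(X,\phi)$ has a factor of positive dimension on which the map is an automorphism. By primitivity $X$ is generically finite over this factor. Comparing degrees gives $\deg\phi=1$.
\end{proof}

\bigskip
\section{Ramification}
\label{sect:ram}

\noindent
In this section $\phi$ is a quasi-finite endomorphism, of degree $d$, of a normal variety $X\subseteq\PP^M$ of dimension $n$, all defined over $K$. Bars denote closures in $\PP^M$. Fix $\delta\geq1$ such that $\phi$ is given by forms of degree $\delta$ on a dense open set $X^\circ\subseteq X$.

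We use the following standard facts about local degrees. Each $p\in X(\CC)$ has arbitrarily small connected analytic neighbourhoods $V$ such that $\phi(V)$ is open and $V\to\phi(V)$ is a finite branched covering of degree $e_p(\phi)$. The number $e_p(\phi)$ is multiplicative under composition. Since $X$ is normal, it equals $1$ exactly when $\phi$ is \'etale at $p$. The sum of the local degrees over any fibre is at most $d$.

Let $R_m\subseteq X$ be the closed set where $\phi^m$ is not \'etale. By multiplicativity,
\begin{equation}
\label{Rm}
R_m\cup\phi^{-1}(R_m)\subseteq R_{m+1}.
\end{equation}

\medskip
\subsection{Curves meet the ramification locus}
Let $C$ be a smooth projective complex curve of genus $g$, and $c:C\to\overline X$ a morphism whose image meets $X$. Write $\deg c=\deg c^*\OO(1)$, and set
$$\chi_m(c)=2g+\#\{q\in C:\ c(q)\notin X\setminus R_m\}.$$
Points are counted without multiplicity. The map $\phi\circ c$ extends to all of $C$. As $\phi$ maps $X$ into $X$, it follows from~\eqref{Rm} that
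\begin{equation}
\label{chi}
\chi_m(\phi\circ c)\leq\chi_{m+1}(c).
\end{equation}

We need the $S$-unit theorem of Brownawell and Masser~\cite{bm}, in the following weak form. Suppose $u_1,\dots,u_t$ are nonzero rational functions on $C$ with all their zeros and poles in a finite set $S$. If $u_1+\dots+u_t=0$ and no proper subsum vanishes, then each $u_i/u_j$ has degree at most $t^2(2g+\#S)$.

\begin{proposition}
\label{abc}
Suppose $\phi$ is primitive and essentially ramified. Then there are positive integers $m$ and $A$, and a proper closed set $W\subset\overline X$ over $k$, such that
$$\deg c\leq A\,\chi_m(c)$$
for every $c:C\to\overline X$ whose image is not contained in $W$.
\end{proposition}

\begin{proof}
Let $L$ be the set of $h\in k(X)$ for which there exist $m$, $A$ and $W$ such that $\deg(h\circ c)\leq A\chi_m(c)$ whenever $c(C)\not\subseteq W$. Here $W$ is understood to contain $\overline X\setminus X$ and the points where $h$ is not regular.

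Degrees of rational functions on a curve are subadditive under sums and products, and are unchanged by inversion. So $L$ is a field containing $k$. The polar divisor of a root of a monic polynomial is at most the sum of the polar divisors of the coefficients. So $L$ is relatively algebraically closed in $k(X)$. By~\eqref{chi}, $L$ is $\phi^*$-stable. By primitivity, $L$ is therefore either $k$ or $k(X)$. In the second case $L$ contains the ratios of the homogeneous coordinates, and we are done. It remains to find one nonconstant element of $L$.

The sets $R_m$ are defined over $K$, and between them they contain infinitely many prime divisors of the $K$-variety $X$. The divisor class group of a normal variety over a finitely generated field is finitely generated~\cite[Chapter~2, \S7]{lang}. So for some $m$ there are $n+1$ rational functions whose divisors on $X$ are $\ZZ$-linearly independent and supported in $R_m$. They are units on $X\setminus R_m$, and they are algebraically dependent. This gives a relation $u_1+\dots+u_t=0$, where the $u_i$ are nonzero constant multiples of distinct monomials in these functions. Taking $t$ minimal, we may assume that no proper subsum is zero. Let $W$ contain $\overline X\setminus X$, $R_m$, and the zeros of all the proper subsums. The $S$-unit theorem now shows that the nonconstant function $u_1/u_2$ is in $L$.
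\end{proof}

\medskip
\subsection{Invariant subvarieties of full degree}

\begin{definition}
An irreducible closed subvariety $Z\subseteq X$ over $k$ is {\em full} if $\phi(Z)\subseteq Z$ and $\phi|_Z:Z\to Z$ has degree $d$.
\end{definition}

If $Z$ is full, then a general point of $Z$ has $d^l$ preimages in $Z$ under $\phi^l$. These are then all of its preimages in $X$, and $\phi^l$ is \'etale at each of them.

Given such a $Z$, fix a projective resolution $\rho:\widetilde Z\to\overline Z$ over $k$ that is an isomorphism over the smooth locus $Z_{\reg}$ of $Z$. We view $Z_{\reg}$ as an open subset of $\widetilde Z$. Let $\phi_l:\widetilde Z\dto\widetilde Z$ be the map induced by $\phi^l$. The point of fullness is that $Z$ inherits the ramification of $\phi$.

\begin{lemma}
\label{inherit}
Suppose $Z$ is full, $p\in Z_{\reg}\cap R_l$, and $\phi_l$ is defined at $p$. Then $\phi_l$ is not \'etale at $p$.
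\end{lemma}

\begin{proof}
Let $V$ be a small neighbourhood of $p$ in $X(\CC)$ on which $\phi^l$ is a branched covering of degree $e_p(\phi^l)\geq2$. The set $\phi^l(V)\cap Z$ is open in $Z(\CC)$ and nonempty, so it contains a generic point $z$ of $Z$. As $\phi^l$ is \'etale at every preimage of $z$, at least two of these preimages lie in $V$. By fullness they are generic points of $Z$. So $\phi_l$ is not injective on $V\cap Z_{\reg}$, and $V$ can be taken arbitrarily small.
\end{proof}

\begin{proposition}
\label{curves}
Suppose $\phi$ is primitive and essentially ramified. There are an integer $b$ and a proper closed set $W\subset\overline X$ over $k$ such that, for every full $Z\not\subseteq W$, the variety $\overline Z$ has a covering curve of degree at most $b$.
\end{proposition}

\begin{proof}
Take $m$, $A$ and $W$ from Proposition~\ref{abc}, and enlarge $W$ to contain $\overline X\setminus X^\circ$. We show that $b=4nA\delta^m$ works. As $\phi$ is ramified we have $d>1$, and so $r:=\dim Z\geq1$.

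Fix a very ample divisor $D$ on $\widetilde Z$. Let $C$ be the intersection of $r-1$ independent generic members of $|D|$, so that $C=\widetilde Z$ when $r=1$. This smooth curve lies in no proper closed subset defined over $k$, and it avoids all such subsets of codimension at least two. In particular every $\phi_l$ is defined along $C$. Put
$$\tilde c_l=\phi_l|_C,\qquad c_l=\rho\circ\tilde c_l,\qquad \kappa_l=-\deg\tilde c_l^{\,*}K_{\widetilde Z}.$$
Then $c_{l+1}=\phi\circ c_l$, and no $c_l$ has image in $W$. In particular $\deg c_{l+1}\leq\delta\deg c_l$.

First, $\deg c_l\to\infty$. Indeed, on a resolution of the map $\rho\circ\phi_l$, the pullback $H_l$ of the hyperplane class is nef, and $H_l^r=d^l\deg\overline Z$. The Khovanskii--Teissier inequality~\cite[Theorem~1.6.1]{laz} gives
$$\deg c_l=H_l\cdot D^{r-1}\geq(H_l^r)^{1/r}(D^r)^{(r-1)/r}\geq d^{l/r}.$$

Next, the Jacobian determinant of $\phi_l$ restricts to a nonzero section of a line bundle on $C$ of degree $K_{\widetilde Z}\cdot C+\kappa_l$. By Lemma~\ref{inherit}, this section vanishes at every point of $C\cap Z_{\reg}\cap R_l$. Only finitely many points of $C$ lie outside $Z_{\reg}$. Hence
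$$\chi_l(c_0)\leq\kappa_l+\gamma,$$
where $\gamma$ depends on $Z$ and $C$ but not on $l$. Using Proposition~\ref{abc} and~\eqref{chi}, we get
$$\deg c_{l+m}\leq\delta^m\deg c_l\leq A\delta^m\chi_m(c_l)\leq A\delta^m\chi_{l+m}(c_0)\leq A\delta^m(\kappa_{l+m}+\gamma).$$
So $\kappa_l\to\infty$, and for all large $l$,
$$\deg c_l\leq2A\delta^m\kappa_l.$$
The constant in this last inequality does not depend on $Z$.

We now apply the bend-and-break theorem of Miyaoka and Mori~\cite{mm}, in the form of~\cite[Theorem~II.5.8]{kollar}. It says that if $f$ is a morphism from a smooth projective curve to a smooth projective variety $V$ with $\deg f^*K_V<0$, and $H$ is nef on $V$, then every point in the image of $f$ lies on a rational curve $\ell$ with
$$H\cdot\ell\leq2\dim V\,\frac{\deg f^*H}{-\deg f^*K_V}.$$
Take $f=\tilde c_l$ for large $l$, and $H=\rho^*\OO(1)$. As $k$ is countable, the image of $f$ contains a generic point of $\widetilde Z$. We obtain a curve $\ell$ through this point with $H\cdot\ell\leq4rA\delta^m\leq b$. Its image under $\rho$ is the required curve.
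\end{proof}

\begin{corollary}
\label{fibration}
In the situation of Proposition~\ref{curves} there is an integer $B$ with the following property. For every full $Z\not\subseteq W$ there is a set of covering curves on $\overline Z$ whose leaves $\Lambda(z)$ satisfy:
\begin{itemize}
\item[(i)] $\dim\Lambda(z)\geq1$ and $\deg\Lambda(z)\leq B$;
\item[(ii)] $\Lambda(\phi(z))$ is the closure of $\phi(\Lambda(z)\cap X)$;
\item[(iii)] if $Z$ is defined over a finite extension $K'$ of $K$, then so is the rational map $z\mapsto\Lambda(z)$ from $Z$ to the Chow variety.
\end{itemize}
\end{corollary}

\begin{proof}
Let $\FF_j$ be the set of all covering curves on $\overline Z$ of degree at most $\delta^jb$, and put $L_j=L_{\FF_j}$. These fields decrease with $j$, and are relatively algebraically closed in $k(Z)$. By Proposition~\ref{curves}, $L_0$ has transcendence degree less than $\dim Z$. So $L_j=L_{j+1}$ for some $j<n$. We use the leaves of $\FF_j$.

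Lemma~\ref{leafdeg} gives (i), with $B=(n\delta^nb)^n$. Since $\phi$ takes members of $\FF_j$ to members of $\FF_{j+1}$, we have $\phi^*L_j=\phi^*L_{j+1}\subseteq L_j$. So $\phi$ maps $\Lambda(z)\cap X$ into $\Lambda(\phi(z))$, and (ii) follows by dimension. Finally, (iii) holds because $\aut(\CC/K')$ preserves $\FF_j$.
\end{proof}

\bigskip
\section{The proof}
\label{sect:proof}

\noindent
We keep the notation of Section~\ref{sect:ram}. The points that we use will satisfy two kinds of condition, the first $p$-adic in origin and the second Galois-theoretic.

\begin{definition}
A point $x\in X(k)$, with orbit closure $Z$, is {\em recurrent} for $\phi$ if
\begin{itemize}
\item[(a)] $Z$ is irreducible;
\item[(b)] $\phi$ is \'etale at every point of the orbit of $x$;
\item[(c)] $x\in\phi(Z)$.
\end{itemize}
A sequence $(x_i)$ in $X(k)$ is {\em Hilbert generic} if the following holds for every finite extension $K'$ of $K$, and every dominant generically finite morphism $X'\to X$ over $K'$ with $X'$ geometrically irreducible. For all but finitely many $i$, the fibre over $x_i$ has $[k(X'):k(X)]$ points, and $\gal(k/K'(x_i))$ permutes them transitively.
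\end{definition}

Taking $X'$ to be an open subset of $X$, we see that a proper closed subset over $k$ contains only finitely many terms of a Hilbert generic sequence.

The next two lemmas follow Amerik~\cite{amerik} and Xu~\cite{xu}. They need neither primitivity nor ramification.

\begin{lemma}
\label{exist}
After replacing $K$ by a finite extension, there are $N\geq1$ and a Hilbert generic sequence of points that are recurrent for $\phi^N$.
\end{lemma}

\begin{proof}
Choose a smooth affine dense open set $X_1\subseteq X$ over $K$ on which $\phi$ is \'etale, and put $X_2=X_1\cap\phi^{-1}(X_1)$. Spread these out over a finitely generated ring with fraction field $K$. We may arrange that the model $\mathcal X_1$ is affine and smooth with geometrically irreducible fibres, that the open set $\mathcal X_2$ meets every fibre, and that $\phi:\mathcal X_2\to\mathcal X_1$ is \'etale. By~\cite{cassels}, the ring embeds in $\ZZ_p$ for some prime $p\geq3$.

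By Hrushovski's theorem, a dominant self-correspondence of a geometrically irreducible variety over a finite field meets the graph of every sufficiently high power of Frobenius; see~\cite{varshavsky}. So there is $\bar x\in\mathcal X_2(\mathbb F_p^{\alg})$ such that $\phi(\bar x)$ is a Frobenius conjugate of $\bar x$. The orbit of $\bar x$ then stays in $\mathcal X_2$ and is periodic. Let $E$ be the unramified extension of $\QQ_p$ with residue field $\mathbb F_p(\bar x)$. Adjoining a root of unity to $K$, we may assume that $K$ is dense in $E$. We embed $k$ in $E^{\alg}$ over $K$.

Let $\mathcal V\subseteq X(E)$ be the set of points of $\mathcal X_1(\OO_E)$ that reduce to $\bar x$. Local coordinates divided by $p$ identify $\mathcal V$ with $\OO_E^n$. In these coordinates the return map is given by restricted power series over $\OO_E$, which reduce modulo $p$ to an invertible affine map. So some $\phi^N$ preserves $\mathcal V$ and is congruent to the identity modulo $p$. By Poonen's theorem~\cite{poonen}, for each $x\in\mathcal V$ there is a tuple $\theta$ of restricted power series in one variable with $\theta(l)=\phi^{Nl}(x)$ for all integers $l\geq0$.

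Suppose $x\in\mathcal V\cap X(k)$. A nonzero restricted power series has finitely many zeros in $\ZZ_p$. So a regular function $h$ on $X_1$ vanishes on the $\phi^N$-orbit of $x$ if and only if $h\circ\theta=0$. These functions form a prime ideal, which gives (a). They all vanish at $\theta(-1)$, and $\phi^N(\theta(-1))=x$ by continuity, which gives (c). Condition (b) holds by construction. Thus every point of $\mathcal V\cap X(k)$ is recurrent for $\phi^N$.

Fix a dominant generically finite map $\pi:X\dto\AA^n$ over $K$. It is \'etale on a nonempty open subset $\mathcal V'$ of $\mathcal V$, and $\pi(\mathcal V')$ is open in $E^n$. Enumerate the countably many covers $X'\to X$ in the definition of Hilbert genericity. Composing with $\pi$, view each as a cover of $\AA^n_K$ by an irreducible $K$-scheme. The field $K$ is Hilbertian, and Hilbert subsets of $K^n$ are dense for the $p$-adic topology~\cite{gj}. So there is $a_i\in K^n\cap\pi(\mathcal V')$ over which each of the first $i$ covers is finite \'etale with irreducible fibre. Choose $x_i\in\mathcal V'$ above $a_i$. Then $x_i\in X(k)$, and $(x_i)$ is Hilbert generic.
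\end{proof}

\begin{lemma}
\label{isfull}
Suppose $(x_i)$ is a Hilbert generic sequence of points that are recurrent for $\phi$. For all but finitely many $i$, the orbit closure of $x_i$ is full and is smooth at $x_i$.
\end{lemma}

\begin{proof}
Write $x=x_i$, and let $Z$ be its orbit closure. By (b), the dimension of the tangent space to $Z$ does not decrease along the orbit. The orbit contains a smooth point of $Z$, so $Z$ is smooth at $x$.

For large $i$, the map $\phi$ is finite \'etale over a neighbourhood of $x$, and $\phi^{-1}(x)$ is a single orbit of $\gal(k/K(x))$. Now $Z$ is defined over $K(x)$, and by (c) it meets $\phi^{-1}(x)$. So $\phi^{-1}(x)\subseteq Z$. Let $Z'$ be a smooth open neighbourhood of $x$ in $Z$ over which $\phi$ is finite \'etale. Then $Z\cap\phi^{-1}(Z')$ is an irreducible component, and hence a connected component, of the smooth scheme $\phi^{-1}(Z')$. It contains the whole fibre over $x$, so it has degree $d$ over $Z'$.
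\end{proof}

\begin{proposition}
\label{dense}
Suppose $\phi$ is primitive and essentially ramified, and $(x_i)$ is a Hilbert generic sequence of points that are recurrent for $\phi$. Then all but finitely many of the $x_i$ have Zariski dense orbits.
\end{proposition}

\begin{proof}
Suppose not. Passing to a subsequence, we may assume that the orbit closure $Z_i$ of $x_i$ is proper for every $i$. By Lemma~\ref{isfull} we may also assume that $Z_i$ is full, is smooth at $x_i$, and is not contained in the set $W$ of Proposition~\ref{curves}. Let $\Lambda_i(z)$ be the leaves on $\overline{Z_i}$ given by Corollary~\ref{fibration}. Their degrees are bounded, so we may assume that their degree and their dimension $e$ do not depend on $i$. Note that $0<e<n$. We will build from them a regular invariant family on $X$. Since $d>1$, this contradicts Proposition~\ref{nofamily}.

Consider the Chow variety of irreducible subvarieties of $\PP^M$ of this degree and dimension. Let $Y_i$ be the closure in it of the image of $z\mapsto\Lambda_i(z)$. Let $Y$ be minimal among the closed subsets over $k$ that contain $Y_i$ for infinitely many $i$, and discard the other indices. Then $Y$ is irreducible, and each of its proper closed subsets over $k$ contains $Y_i$ for only finitely many $i$.

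For $y\in Y$, let $F_y$ be the corresponding subvariety of $\PP^M$. Containment in a given closed set is a closed condition on $y$. Hence $F_y\subseteq\overline X$ for all $y$. If the generic $F_y$ lay in a proper closed subset of $\overline X$ over $k$, then so would every $Z_i$, and hence every $x_i$. This is impossible, so the generic $F_y$ is covering.

On a dense open subset of $Y$, the Chow point of the closure of $\phi(F_y\cap X)$ is given by a morphism $\psi$. For large $i$ this open set meets $Y_i$, and by Corollary~\ref{fibration}(ii), $\psi$ maps $Y_i$ dominantly to itself. These $Y_i$ have dense union in $Y$. So $\psi$ is a dominant rational self-map of $Y$, and the $F_y\cap X$ form an invariant family.

It remains to show that the family is regular. Let $I\subseteq X\times Y$ be the locus of $(x,y)$, where $y$ is generic in $Y$ and $x$ is generic in $F_y$ over $k(y)$. If the family is not regular, then the projection $I\to X$ factors through a dominant rational map $\alpha:I\dto X'$, where $X'\to X$ is a generically finite morphism of degree greater than $1$. Let $K'$ be a finite extension of $K$ over which all of this is defined.

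For all $y$ in a dense open subset of $Y$, the fibre of $I$ over $y$ is $F_y\cap X$, and $\alpha$ is defined at a general point of that fibre. So for large $i$, the formula
$$z\mapsto\alpha\big(z,\Lambda_i(z)\big)$$
defines a rational section $Z_i\dto X'$ of $X'\to X$ over $Z_i$. By Corollary~\ref{fibration}(iii) it is defined over $K'(x_i)$. For large $i$, the morphism $X'\to X$ is finite over a neighbourhood of $x_i$. As $Z_i$ is smooth at $x_i$, the section is regular there. Its value is a $K'(x_i)$-rational point of $X'$ above $x_i$. This contradicts Hilbert genericity.
\end{proof}

\begin{theorem}
\label{main}
If a quasi-finite endomorphism $\phi$ of a normal variety $X$ is totally primitive and essentially ramified, then some point of $X(k)$ has a Zariski dense orbit.
\end{theorem}

\begin{proof}
Take $N$ and $(x_i)$ from Lemma~\ref{exist}. The map $\phi^N$ is primitive, and it is essentially ramified by~\eqref{Rm}. Apply Proposition~\ref{dense} to $\phi^N$.
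\end{proof}

\begin{corollary}
\label{poly}
Suppose $\phi:\AA^n\to\AA^n$ is quasi-finite and totally primitive, with nonconstant Jacobian determinant. Then some point of $k^n$ has a Zariski dense orbit. If $\phi$ is essentially ramified and has algebraic coefficients, then for some number field $K$ the points with dense orbits have positive lower density in the lattice $\OO_K^n$.
\end{corollary}

\begin{proof}
For the first statement we may assume, by Theorem~\ref{main}, that $\phi$ is not essentially ramified. Let $P_1,\dots,P_s$, with $s\geq1$, be irreducible equations for the prime divisors along which the iterates of $\phi$ ramify. By~\eqref{Rm}, each $P_i\circ\phi$ is a constant multiple of a monomial in the $P_j$. So $P=(P_1,\dots,P_s):\AA^n\dto\mathbb G_m^s$ is equivariant for a map $\psi$ that is a group endomorphism followed by a translation. Let $V$ be the closure of the image of $P$. It is a factor of positive dimension, so $\dim V=n$.

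The system $(V,\psi)$ has no nonconstant invariant rational function. Otherwise primitivity would give $n=1$ and $\deg\phi=1$, and the Jacobian would be constant. By~\cite{ac}, some complex point of $V$ therefore has a dense orbit. That orbit lies in a finitely generated subgroup of $\mathbb G_m^s(\CC)$. By Laurent's theorem~\cite{laurent}, $V$ is a translate of a subtorus, and so $V\cong\mathbb G_m^n$. The conjecture holds for dominant regular self-maps of tori~\cite{gs}, so $V(k)$ contains a dense orbit. Some point of this orbit is of the form $P(x)$ with $x\in k^n$, and then the orbit of $x$ is dense.

For the second statement, run the proof of Lemma~\ref{exist} with $K$ a number field, $\mathcal X_1$ open in affine space, and $\pi$ the identity. Then $\mathcal V\cap\OO_K^n$ is a congruence class modulo a prime of $K$, and its points are recurrent for $\phi^N$. There is a Hilbert subset of $K^n$ in which every point of this class has a dense orbit. Otherwise we could choose a Hilbert generic sequence contradicting Proposition~\ref{dense}. The complement of a Hilbert set is thin, and so has density zero in $\OO_K^n$; see~\cite[Chapter~13]{serre}.
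\end{proof}

\begin{corollary}
\label{products}
If $(X_1,\phi_1),\dots,(X_s,\phi_s)$ satisfy the hypotheses of Theorem~\ref{main}, then their product $(X,\phi)$ has a $k$-point with Zariski dense orbit.
\end{corollary}

\begin{proof}
By Lemma~\ref{exist}, after replacing $\phi$ by an iterate, $X$ has a Hilbert generic sequence of recurrent points. Its projection to each $X_j$ is again a Hilbert generic sequence of recurrent points. By Lemma~\ref{isfull} and Proposition~\ref{dense}, some term of the sequence has an orbit closure $Z$ that is full and dominates every $X_j$.

Let $(z_1,\dots,z_s)$ be generic in $Z$. By fullness, $Z$ contains $S_1\times\dots\times S_s$, where $S_j$ is the increasing union of the fibres $\phi_j^{-l}(\phi_j^l(z_j))$. It suffices to show that each $S_j$ is dense in $X_j$. The closure of $S_j$ is defined over $k(\phi_j^l(z_j))$ for every $l$. Identifying $k(z_j)$ with $k(X_j)$, it is therefore defined over
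$$L=\bigcap_{l\geq0}(\phi_j^*)^l\,k(X_j).$$
This field is $\phi_j^*$-stable. As $\deg\phi_j>1$, the extension $k(X_j)/L$ is not finite. By primitivity, $L=k$. So the closure of $S_j$ is defined over $k$ and contains the generic point $z_j$, and hence is all of $X_j$.
\end{proof}

\end{document}
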